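# Leray–Hopf solutions for shear-thinning fluids below the compactness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Incompressible power-law fluids are known to have global Leray–Hopf solutions for all finite-energy data when the exponent satisfies $p>2d/(d+2)$. We prove the same for $1<p<2d/(d+2)$. The result holds for every maximal monotone constitutive law with $p$-growth, on the torus and on every bounded open set. At $p=2d/(d+2)$ we construct weak solutions in the energy class for all data, with an arbitrarily small error in the energy inequality. The method also gives admissible weak solutions of the Euler equations in bounded domains for all $L^2$ data.

## 1. Introduction

Let $\Omega$ be a bounded open subset of $\mathbb R^d$, with the no-slip condition, or the flat torus, where all velocity fields are taken with mean zero. We study

$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla\pi=\operatorname{div}S,\qquad \operatorname{div}v=0,\qquad (Dv,S)\in\mathcal A,\qquad v(0)=v_0. \tag{1.1}$$

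Here $Dv$ is the symmetric gradient, with values in the space $\mathbb S$ of symmetric matrices. The constitutive law $\mathcal A\subset\mathbb S\times\mathbb S$ is a *$p$-graph*: it is maximal monotone, contains $(0,0)$, and satisfies

$$S:D\ge c\,(|D|^p+|S|^{p'})-C\qquad\text{for }(D,S)\in\mathcal A,\quad c>0.$$

Examples are the power law $S=(\nu_0+|D|^2)^{(p-2)/2}D$ with $\nu_0\ge0$, Herschel–Bulkley fluids, and $S\in\partial F(D)$ for a convex potential $F\ge F(0)$ of $p$-growth.

Let $\mathcal V$ be the space of smooth, compactly supported, divergence-free fields. Let $H$ be its closure in $L^2$, and $V$ its closure in $L^2\cap W^{1,p}$. We write $\langle\cdot,\cdot\rangle$ for spatial pairings and $\|\cdot\|$ for the $L^2(\Omega)$ norm.

A *weak solution* consists of $v\in C_w([0,\infty);H)\cap L^p_{\rm loc}([0,\infty);V)$ and $S\in L^{p'}_{\rm loc}([0,\infty);L^{p'})$ such that $(Dv,S)\in\mathcal A$ a.e. and

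$$\langle v(t)-v_0,\phi\rangle+\int_0^t\langle S-v\otimes v,D\phi\rangle=0\qquad(\phi\in\mathcal V,\ t\ge0). \tag{1.2}$$

Its dissipation and total energy are

$$\mathcal D_v(t)=\int_0^t\langle S,Dv\rangle,\qquad \mathcal E_v(t)=\tfrac12\|v(t)\|^2+\mathcal D_v(t).$$

It is a *Leray–Hopf solution* if $\mathcal E_v(t)\le E:=\frac12\|v_0\|^2$ for all $t$. Put $p_*=2d/(d+2)$, so that $p_*=6/5$ for $d=3$.

### Previous results

Ladyzhenskaya [La] and Lions [Li] proved existence for $p\ge(3d+2)/(d+2)$. After several improvements, including [MNR, Wo], Diening, Růžička and Wolf [DRW] reached $p>p_*$. See [BGMS, BDS, BMR] for monotone graphs and the energy inequality. This is exactly the range in which $W^{1,p}$ embeds compactly in $L^2$.

For $p\le p_*$, Abbatiello and Feireisl [AF] constructed *dissipative solutions* for all data. These satisfy an energy inequality, but the momentum equation contains an unknown measure-valued Reynolds stress, and the constitutive law is relaxed.

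Burczak, Modena and Székelyhidi [BMS] used convex integration on the torus. For $p<p_*$ they obtained non-unique Leray–Hopf solutions for certain data produced by their construction. For arbitrary data they obtained distributional solutions with $\nabla v\in L^r$, $r<p_*$. These satisfy no energy inequality and attain the datum only weakly in $L^2$.

For the Euler equations on the torus, Demmel and Wiedemann [DW] recently proved that every $L^2$ datum has an admissible weak solution. They leave domains with boundary open [DW, §1.4].

### New results

**Theorem 1.** *Let $d\ge3$, $1<p<p_*$, and let $\mathcal A$ be a $p$-graph. For every $v_0\in H$, problem (1.1) has a global Leray–Hopf solution. It can be chosen with $\mathcal E_v(t)=E$ for almost every $t$.*

In particular, the datum is attained strongly, and $\mathcal E_v(t)\le\mathcal E_v(s)$ for almost every $s$, including $s=0$, and all $t\ge s$. For $\mathcal A=\partial F$ on the torus, this is a dissipative solution in the sense of [AF] with zero Reynolds stress and the exact constitutive law.

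**Theorem 2.** *Let $d\ge3$, let $\mathcal A$ be a $p_*$-graph, and let $\omega:(0,\infty)\to(0,\infty)$ be continuous and nondecreasing. For every $v_0\in H$ there is a global weak solution with $v\in C([0,\infty);H)$ and $\mathcal E_v(t)\le E+\omega(t)$ for all $t>0$.*

**Theorem 3.** *Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be bounded and open. For every $v_0\in H$ there is $v\in C_w([0,\infty);H)$ solving the Euler equations, that is, (1.2) with $S=0$, such that $\|v(t)\|\le\|v_0\|$ for all $t$, with equality for almost every $t$.*

Together with the earlier results, Theorems 1 and 2 show that the power-law system has weak solutions in the energy class for all data and **every $p>1$**, and Leray–Hopf solutions for every such $p\neq p_*$. We do not obtain the exact energy inequality at $p=p_*$, and we do not treat $p=1$.

### Method

As in [DS, DW], we seek a subsolution with energy to spare and then apply convex integration. For Euler, [DW] creates spare energy by averaging a subsolution with a restarted one. With a nonlinear stress, neither weak limits nor averages preserve the constitutive law.

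Our main new step is a two-fluid construction (Section 5). The first fluid follows a sequence of approximate solutions. Mass passes from it to a second fluid, whose stress is defined so that the *mixture* obeys the constitutive law exactly. Monotonicity gives the resulting cross term a favourable sign, and any loss of compactness becomes spare energy. Where no compactness is lost, a div–curl lemma with $L^1$ errors identifies the stress (Section 4).

The convex integration step (Section 7) combines jets and temporal correctors [BV, BCV, BMS] with an idea of Bruè, Colombo and Kumar [BCK]: use one moving vortex at a time and average the force it leaves behind. See also [NW]. We measure Reynolds stresses by duality, as for energy-variational solutions [ELS]. The approximate velocities then need to be mollified only in time, which is why the boundary causes no difficulty. Regularizations that switch off at the initial time also appear in [CZZ, DW].

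## 2. Preliminaries

We work on subintervals of $[0,1]$, with $1<p<2$. The *inviscid case* of Theorem 3 is treated at the same time. There $V=H$, all stresses are zero, and all statements about $\mathcal A$ or $L^p$ gradients are omitted.

We write $u_h$ for backward mollification in time, with a smooth probability kernel supported in $(0,h)$.

A *tolerance* on $(a,1]$ is a continuous, positive, nondecreasing function. Every positive nondecreasing function $s$ dominates a tolerance, namely $\int_a^ts$. We often use the following fact for a tolerance $\eta$ and $k\ge1$:

$$\text{if }c_k=0\text{ on }(a,s_k),\ s_k>a,\text{ and }\sup c_k\le2^{-k}\eta(s_k),\text{ then }\textstyle\sum_kc_k\le\eta. \tag{2.1}$$

On a $p$-graph, $S:D\ge0$ and $|S|\le C(1+|D|)^{p-1}$. The element of least norm defines a Borel selection $\mathsf S:\mathbb S\to\mathbb S$.

**Lemma 1 (Minty).** *Suppose $(D_n,S_n)\in\mathcal A$ a.e. and $(D_n,S_n)\rightharpoonup(D,S)$ in $L^p\times L^{p'}$. For bounded measurable $\eta\ge0$,*
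$$\liminf\int\eta\,S_n:D_n\ge\int\eta\,S:D.$$
*If equality holds, then $(D,S)\in\mathcal A$ a.e. on $\{\eta>0\}$.*

*Proof.* Pass to a subsequence realizing the lower limit. Integrate $\eta(S_n-S_k):(D_n-D_k)\ge0$, and let $k\to\infty$ and then $n\to\infty$. This gives the inequality. In the case of equality, apply it to $\eta1_B$ and $\eta1_{B^c}$ to get convergence on every measurable set $B$. Hence $(S-S'):(D-D')\ge0$ a.e. on $\{\eta>0\}$ for each $(D',S')\in\mathcal A$, and maximality concludes. ∎

### A space of forces

Let $Z_2$ be the closure of $\mathcal V$ in $H^1$, and set

$$Z=\{\phi\in Z_2:D\phi\in L^\infty\},\qquad\|\phi\|_Z=\|D\phi\|_\infty.$$

Then $\mathcal V\subset Z\subset V$, and $\langle\phi\otimes\phi,D\phi\rangle=0$ for $\phi\in Z$. The unit ball of $Z$ is closed in $H$. By the Korn and Morrey inequalities, applied after extension by zero, it is uniformly bounded and equicontinuous on $\overline\Omega$.

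For $M\in L^1(\Omega;\mathbb S)$, let $-\operatorname{div}M$ denote the functional $\phi\mapsto\langle M,D\phi\rangle$ on $Z$. Let $Y$ be the space of these functionals, with the dual norm. Since $DZ$ is weak-$*$ closed in $L^\infty$, the space $Y$ is a quotient of $L^1$ and $Y^*=Z$. Define

$$\ell(\phi)=2\operatorname*{ess\,sup}_\Omega\lambda_{\max}(D\phi),\qquad\Gamma(f)=\sup\{\langle f,\phi\rangle:\phi\in Z,\ \ell(\phi)\le1\}.$$

As $D\phi$ is trace-free, $\frac2d\|\phi\|_Z\le\ell(\phi)\le2\|\phi\|_Z$. Thus $\Gamma$ is sublinear, and

$$\tfrac12\|f\|_Y\le\Gamma(f)\le\tfrac d2\|f\|_Y,\qquad\Gamma(-\operatorname{div}M)\le\tfrac12\int_\Omega\operatorname{tr}M\quad\text{if }M\ge0. \tag{2.2}$$

Fix $\psi\in C_c^\infty(0,1)$ with $\int\psi^2=1$. Consider a segment $\{x+sL\xi:0\le s\le1\}\subset\Omega$ with $|\xi|=1$ and $L>0$. On the torus we require it to lie in a coordinate ball. The associated *bar* is the vector measure $b$ given by

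$$\langle b,\phi\rangle=-\frac2L\int_0^1(\psi^2)'(s)\,\xi\cdot\phi(x+sL\xi)\,ds. \tag{2.3}$$

**Lemma 2.**

(a) *Every finite vector measure $k$ on $\overline\Omega$ defines an element of $Y$. For each $\eta>0$ there is a finite-rank operator $Pk=\sum_i\langle k,\zeta_i\rangle\phi_i$, with continuous $\zeta_i$ and $\phi_i\in\mathcal V$, such that $\|Pk-k\|_Y\le\eta|k|(\overline\Omega)$ for all $k$.*

(b) *The set $\{\Gamma\le1\}$ lies in the closed convex hull of the bars.*

*Proof.* (a) The Riesz theorem in $Z_2$ shows that $L^2$ fields define elements of $Y$. An element of $Z\subset H$ that annihilates $\mathcal V$ is zero, so $\mathcal V$ is dense in $Y$. By equicontinuity of the unit ball of $Z$, point masses are limits of $L^2$ fields in the dual norm. For the same reason, moving the mass of $k$ to finitely many points by a fine partition of unity changes $k$ by at most $\frac\eta2|k|(\overline\Omega)$. Approximating these point masses by elements of $\mathcal V$ gives $P$.

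(b) By Hahn–Banach it suffices to show that $\beta:=\sup_b\langle b,\phi\rangle\ge\ell(\phi)$ for $\phi\in Z$. Let $\phi^\varepsilon$ be a spatial mollification. Averaging over translates gives $\langle b,\phi^\varepsilon\rangle\le\beta$ for bars at distance greater than $\varepsilon$ from the boundary. Integrate by parts in (2.3) and let $L\to0$. This gives $2\xi\cdot D\phi^\varepsilon(x)\xi\le\beta$. Now let $\varepsilon\to0$. ∎

By (a), $H$ embeds compactly in $Y$. So on bounded subsets of $H$, weak convergence is convergence in $Y$.

### Pairs

A *pair* on $[a,1]$ consists of $v\in C_w([a,1];H)\cap L^p(a,1;V)$ and $S\in L^{p'}$ with $(Dv,S)\in\mathcal A$ a.e. Its dissipation $\mathcal D_v$ is counted from the initial time. The pair has *defect at most* $\rho$, where $0\le\rho\in L^\infty(a,1)$, if for each $\phi\in Z$ the function $\langle v,\phi\rangle$ is absolutely continuous and

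$$\frac d{dt}\langle v,\phi\rangle+\langle S-v\otimes v,D\phi\rangle\le\rho\,\ell(\phi)\quad\text{a.e.} \tag{2.4}$$

A pair with defect zero is a weak solution.

A pair is *regular* if $v\in C((a,1];H)$ and the left side of (2.4) equals $\langle f,\phi\rangle$, in distributions, for some $f\in C((a,1];Y)$. We call $f$ the *residual*. If $\Gamma(f)$ is bounded, the defect is at most $\Gamma(f)$.

Pairs with bounded total energies and bounded defects are equicontinuous with values in $Y$. Any sequence of them therefore has a subsequence converging in $C([a,1];Y)$ and weakly in $L^p(V)\times L^{p'}$.

## 3. A regularized problem

We add the dissipation $\epsilon(t)\|u\|_Z$. It gives compactness, while the corresponding force has norm at most $\epsilon(t)$ on $Z$. For $\Lambda\equiv1$, the next lemma is this regularization of (1.1). The general case describes the second fluid.

**Lemma 3.** *Let $\Lambda\in C^1([a,1];[\frac12,1])$ be nondecreasing, $\mu=1-\Lambda$ and $\gamma=\Lambda'/\Lambda$. Let $U\in L^p(V)$, $\Sigma\in L^{p'}$, $\bar v\in L^\infty(H)$, $u_a\in H$, and let $\epsilon$ be a tolerance. Then there are*
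$$u\in C_w([a,1];H)\cap C((a,1];H)\cap L^p(V),\qquad T\in L^{p'},$$
*with $u(a)=u_a$ and $(\Lambda Du+\mu DU,\ \Lambda T+\mu\Sigma)\in\mathcal A$ a.e., such that the following hold. For $\phi\in Z$, the function $\langle u,\phi\rangle$ is absolutely continuous and*

$$\Big|\frac d{dt}\langle u,\phi\rangle+\langle T-u\otimes u,D\phi\rangle+\gamma\langle u-\bar v,\phi\rangle\Big|\le\epsilon\|\phi\|_Z. \tag{3.1}$$

*For every $t$,*

$$\frac{\Lambda(t)}2\|u(t)\|^2+\int_a^t\Lambda\langle T,Du\rangle\le\frac{\Lambda(a)}2\|u_a\|^2+\int_a^t\frac{\Lambda'}2\|\bar v\|^2. \tag{3.2}$$

*Proof.* **Galerkin approximation.** Choose a sequence that is $H^1$-dense in the unit ball of $Z$, and let $Z^m$ be the span of its first $m$ terms. We solve

$$\langle\partial_tu_m,\phi\rangle+\langle T_m-u_m\otimes u_m,D\phi\rangle+\gamma\langle u_m-\bar v,\phi\rangle+\epsilon\langle\xi_m,\phi\rangle=0\qquad(\phi\in Z^m).$$

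Here $u_m(t)\in Z^m$, the initial value is the $L^2$ projection of $u_a$, the fields $(Du_m,T_m)$ satisfy the stated inclusion, and $\xi_m$ is a subgradient of $\|\cdot\|_Z$ on $Z^m$ at $u_m$. By Young's inequality the inclusion implies

$$T_m:Du_m\ge c(|Du_m|^p+|T_m|^{p'})-C(1+|DU|^p+|\Sigma|^{p'}).$$

Solutions exist by the usual argument (compare [BGMS]). One mollifies $\mathsf S$ and the norm on $Z^m$, solves the resulting Carathéodory system, and removes the mollification with $m$ fixed. The velocities converge uniformly in $Z^m$, so monotonicity gives both inclusions.

Testing with $u_m$ gives

$$\frac d{dt}\frac12\|u_m\|^2+\langle T_m,Du_m\rangle+\gamma\langle u_m-\bar v,u_m\rangle+\epsilon\|u_m\|_Z=0. \tag{3.3}$$

Hence, along a subsequence, $u_m\to u$ in $C_w(H)$ and weakly in $L^p(V)$, and $T_m\rightharpoonup T$ in $L^{p'}$. Also $\int\epsilon\|u_m\|_Z\le C$, and by Fatou's lemma the same holds for $u$. Since

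$$\|u_m-u\|^2\le\|u_m-u\|_Y\|u_m-u\|_Z,$$

we get $\int\epsilon\|u_m-u\|^2\to0$, and so $u_m\to u$ in $L^2(H)$.

This gives (3.1) on $\bigcup Z^m$, and then on $Z$ by the choice of the spaces $Z^m$. To obtain (3.2), multiply (3.3) by $\Lambda$, use $\langle u_m-\bar v,u_m\rangle\ge\frac12\|u_m\|^2-\frac12\|\bar v\|^2$, and pass to the limit with Lemma 1. That lemma applies because $(\Lambda T_m+\mu\Sigma):(\Lambda Du_m+\mu DU)$ differs from $\Lambda^2T_m:Du_m$ by weakly convergent terms.

**The inclusion.** Mollify (3.1) in time and take $\phi=u_h(t)$, noting that $\|u_h\|_Z\le(\|u\|_Z)_h$. Integrate against $0\le\eta\in C_c^1(a,1)$.

In the convective term, move the mollifier from $Du_h$ to the other factor. That factor is then bounded in $L^\infty_tL^1_x$ and converges in $L^1$ to $\eta\,u\otimes u$. Since $\|u\|_Z\in L^1_{\rm loc}((a,1])$, the term tends to $\int\eta\langle u\otimes u,Du\rangle=0$. Therefore

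$$-\int\frac{\eta'}2\|u\|^2+\int\eta\big(\langle T,Du\rangle+\gamma\langle u-\bar v,u\rangle+\epsilon\|u\|_Z\big)\ge0.$$

Comparison with (3.3) gives $\limsup\int\eta\langle T_m,Du_m\rangle\le\int\eta\langle T,Du\rangle$. Lemma 1 yields the inclusion.

**Continuity.** Test the difference of two mollified versions of (3.1) with $u_h-u_k$. This shows that the derivatives of $\|u_h-u_k\|^2$ are equi-integrable on compact subsets of $(a,1]$. These functions tend to zero in $L^1_{\rm loc}$ as $h,k\to0$, hence locally uniformly. Thus $u\in C((a,1];H)$. ∎

## 4. Strong convergence identifies the stress

The truncation arguments of [DRW, BDS] use convergence of $v_n\otimes v_n$ in some $L^s$ with $s>1$. We need the case $s=1$.

**Lemma 4.** *Let $(v_n,S_n)$ be pairs on a time interval $I$, with defects at most $\rho_n$, where $\int_I\rho_n\to0$. Suppose $v_n\to v$ in $L^2(I;H)$ and weakly in $L^p(I;V)$, and $S_n\rightharpoonup S$ in $L^{p'}$. Then $(Dv,S)\in\mathcal A$ a.e.*

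*Proof.* **Step 1: a linear operator.** For $\kappa>0$ and compactly supported $F\in L^2(\mathbb R^{1+d};\mathbb S)$, let $\zeta$ solve

$$\partial_t\zeta-\kappa\operatorname{div}D\zeta+\nabla\pi=\operatorname{div}F,\qquad\operatorname{div}\zeta=0,$$

with $\zeta=0$ for very negative times. Put $\mathcal KF=D\zeta$. The energy identity gives

$$\int(\kappa\mathcal KF+F):\mathcal KF\le0, \tag{4.1}$$

so $\kappa\mathcal K$ is bounded on $L^2$.

For $\kappa=1$, the maps $F\mapsto\zeta$ and $\mathcal K$ are convolutions with first and second spatial derivatives of the Oseen kernel $O$. This kernel vanishes for $t<0$, and $|\partial_t^i\nabla^jO|\le C(|x|+\sqrt t)^{-d-2i-j}$ for $t>0$ [LR, Ch. 11]. Hence $\nabla O$ is locally integrable, and $\nabla^2O$ satisfies Hörmander's condition for the parabolic metric. Indeed, for a shift of parabolic size $r$, use the mean value theorem where $|t|>2r^2$ and the size bound elsewhere.

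By the Calderón–Zygmund theorem [St, Ch. I, §5], $\mathcal K$ is of weak type $(1,1)$ and bounded on $L^p$. Rescaling time shows that these bounds for $\kappa\mathcal K$ do not depend on $\kappa$.

**Step 2: reduction.** Put $w_n=v_n-v$ and $G_n=S_n-S$. Let $\nu$ be the Young measure generated by a subsequence of $(Dw_n,G_n)$. It has mean zero, and $\nu_{t,x}$ is supported in $\mathcal A-(Dv,S)(t,x)$. So for $(D',S')\in\mathcal A$,

$$0\le(S-S'):(Dv-D')+\int G:D\,d\nu(D,G).$$

By maximality it suffices to show, for every small cylinder $Q\Subset I\times\Omega$, that

$$\int_Q\int G:D\,d\nu\le0. \tag{4.2}$$

By (2.4) and Hahn–Banach, near $\overline Q$ we have $\partial_tw_n+\nabla\pi_n=\operatorname{div}(G_n+H_n)$, where the $H_n$ are $\mathbb S$-valued measures whose mass tends to zero. Mollifying at sufficiently small scales does not change $\nu$. We may therefore assume that all fields are smooth on $\overline Q$ and that $H_n\to0$ in $L^1(Q)$.

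**Step 3: localization.** Fix $k\ge1$, put $\kappa=k^{p-2}$, and let $\zeta_n$ correspond to

$$F_n=1_Q(G_n+H_n-\kappa Dw_n).$$

Convolution with a locally integrable kernel is bounded on $L^1(Q)$ and compact on $L^p(Q)$. Hence $\zeta_n\to0$ in $L^1(Q)$.

The difference $w_n-\zeta_n$ solves the homogeneous Stokes system in $Q$. Its vorticity solves the heat equation, and so tends to zero locally smoothly. Interior elliptic estimates at each time give $\nabla(w_n-\zeta_n)\to0$ in $L^1_{\rm loc}(Q)$. Thus

$$Dw_n-\mathcal KF_n\to0\quad\text{in measure on }Q. \tag{4.3}$$

**Step 4: truncation.** Let $\mathcal T_kD=D\min(1,k/|D|)$. Write $1_QDw_n=a_n+b_n+c_n$, where

$$a_n=1_Q\mathcal T_kDw_n,\qquad c_n=1_Q(Dw_n-\mathcal T_{l_n}Dw_n).$$

If $l_n\to\infty$ slowly enough, then $c_n\to0$ in $L^1$ and

$$\limsup_n\|b_n\|_{L^p}^p\le\tau_k^p:=\int_Q\int|D-\mathcal T_kD|^p\,d\nu.$$

Set $y_n=\mathcal K(1_QG_n-\kappa a_n)-a_n$. By (4.3) and the weak type bound, $y_n-b_n-\kappa\mathcal Kb_n\to0$ in measure on $Q$. Since $p<2<p'$, the sequence $y_n$ is bounded in $L^2$, and $|y_n|^p$ is equi-integrable. It follows that $\limsup\|y_n\|_{L^p(Q)}\le C\tau_k$, with $C$ independent of $k$.

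Apply (4.1) with $F=1_QG_n-\kappa a_n$, and discard the nonnegative part outside $Q$. This gives $\int_Q(G_n+\kappa y_n):(a_n+y_n)\le0$, and hence

$$\int_QG_n:a_n\le\|G_n+\kappa a_n\|_{L^{p'}(Q)}\|y_n\|_{L^p(Q)}.$$

The first factor is bounded independently of $n$ and $k$, because $\kappa|a_n|\le|Dw_n|^{p-1}$. Therefore $\int_Q\int G:\mathcal T_kD\,d\nu\le C\tau_k$. Letting $k\to\infty$ proves (4.2). ∎

## 5. Turning loss of compactness into spare energy

For a pair on $[0,1]$, write $e=E-\mathcal E_v$.

**Proposition 5.** *For every $v_0\in H$ there are a time $a\in[0,1]$ and a pair on $[0,1]$, with $v(0)=v_0$ and defect at most $\rho$, such that:*

1. *On $[0,a]$ we have $\rho=0$ and $e\ge0$, and $e=0$ a.e.*
2. *On $(a,1]$ we have $\rho\le e-\sigma_0$ a.e., for some tolerance $\sigma_0$.*

*Proof.* **Step 1: the first loss.** Lemma 3 with $\Lambda=1$ and $\epsilon=1/n$ gives pairs $(U_n,S_n)$ starting from $v_0$. Their dissipations $\mathcal D_n$ satisfy $\frac12\|U_n\|^2+\mathcal D_n\le E$. Pass to a subsequence such that $U_n\to\bar v$ in $C([0,1];Y)$ and weakly in $L^p(V)$, and $S_n\rightharpoonup\bar S$. By Helly's theorem we may also assume $\mathcal D_n\to\mathcal D$ pointwise. Define

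$$\delta=E-\mathcal D-\tfrac12\|\bar v\|^2\ge0,\qquad j(t)=\mathcal D(t)-\int_0^t\langle\bar S,D\bar v\rangle,\qquad t_*=\max\Big\{t:\int_0^t\delta=0\Big\}.$$

By Lemma 1, $j$ is nondecreasing, and $j(0)=0$.

When $\delta(t)=0$ we have $\limsup\|U_n(t)\|\le\|\bar v(t)\|$. Hence $U_n\to\bar v$ in $L^2(0,t_*;H)$. By Lemma 4, $(v,S):=(\bar v,\bar S)$ is a pair with defect zero on $[0,t_*]$, and there $e=\delta+j$. If $t_*=1$, go to Step 5.

**Step 2: the first fluid.** On $[t_*,1]$ put

$$\Lambda=\frac{1+t}2,\qquad\mu=1-\Lambda,\qquad\sigma(t)=\frac14\int_{t_*}^t\Lambda'\delta,\qquad\epsilon=\frac\sigma d.$$

By the definition of $t_*$, the function $\sigma$ is a tolerance on $(t_*,1]$.

Choose continuity points $t_k\downarrow t_*$ of $\mathcal D$, and disjoint closed intervals $J_k\subset(t_*,1)$ around them. Let $(\chi_k)$ be a smooth partition of unity on $(t_*,1]$ that switches from $\chi_{k+1}=1$ to $\chi_k=1$ across $J_k$ and is locally constant elsewhere. For indices $n_k\to\infty$, set

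$$U=\sum\chi_kU_{n_k},\qquad\Sigma=\sum\chi_kS_{n_k},\qquad B=\sum\chi_k\mathcal D_{n_k},$$

$$g=\sum\chi_k\langle S_{n_k},DU_{n_k}\rangle-\langle\Sigma,DU\rangle=\sum\chi_k\chi_{k+1}\langle S_{n_k}-S_{n_{k+1}},DU_{n_k}-DU_{n_{k+1}}\rangle\ge0.$$

The function $g$ vanishes outside the intervals $J_k$. By coercivity,

$$\int_{J_k}g\le C\big(|J_k|+\operatorname{osc}_{J_k}\mathcal D_{n_k}+\operatorname{osc}_{J_k}\mathcal D_{n_{k+1}}\big).$$

First choose the $J_k$ short, and then the $n_k$ large. By (2.1) we can arrange that, for all $t>t_*$,

$$\sum_k\Big(\frac{\chi_k}{n_k}+(\chi_k+|\chi_k'|)\|U_{n_k}-\bar v\|_Y\Big)\le\epsilon, \tag{5.1}$$

$$\int_{t_*}^t\sum_k(\chi_k+|\chi_k'|)\,|\mathcal D_{n_k}-\mathcal D|\le\sigma(t),\qquad\int_{t_*}^tg\le\sigma(t). \tag{5.2}$$

Since $\sum\chi_k'=0$,

$$B'=\langle\Sigma,DU\rangle+g+\sum\chi_k'(\mathcal D_{n_k}-\mathcal D). \tag{5.3}$$

As $0\le B\le E$, it follows that $\sum\chi_k\langle S_{n_k},DU_{n_k}\rangle$ is integrable. By coercivity and convexity, $U\in L^p(V)$ and $\Sigma\in L^{p'}$. Since each $\mathcal D_n$ is nondecreasing, $B(t_*+)\ge\mathcal D(t_*)$. By (5.1), $U(t)\rightharpoonup\bar v(t_*)$ as $t\downarrow t_*$.

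**Step 3: the mixture.** Let $(u,T)$ be given by Lemma 3 on $[t_*,1]$, with these $\Lambda,U,\Sigma,\bar v,\epsilon$ and initial value $\bar v(t_*)$. Define

$$v=\Lambda u+\mu U,\qquad S=\Lambda T+\mu\Sigma,\qquad M=\Lambda\,u\otimes u+\mu\sum\chi_kU_{n_k}\otimes U_{n_k}.$$

Then $(v,S)$ is a pair continuing the one from Step 1, and $M\ge v\otimes v$ by convexity. We have

$$\partial_tv=\Lambda\big(\partial_tu+\gamma(u-\bar v)\big)+\mu\sum\chi_k\partial_tU_{n_k}+\Lambda'(\bar v-U)+\mu\sum\chi_k'(U_{n_k}-\bar v).$$

So (3.1) and (5.1) give

$$\frac d{dt}\langle v,\phi\rangle+\langle S-M,D\phi\rangle\le2\epsilon\|\phi\|_Z\le\sigma\,\ell(\phi).$$

By (2.2), the defect is at most

$$\rho=\tfrac12\int_\Omega\operatorname{tr}M-\tfrac12\|v\|^2+\sigma. \tag{5.4}$$

**Step 4: the energy.** All time integrals in this step run from $t_*$ to $t$. Since $\frac12\|\bar v\|^2=E-\mathcal D-\delta$, inequality (3.2) gives

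$$\frac\Lambda2\|u\|^2+\int\Lambda\langle T,Du\rangle\le\Lambda(t_*)(E-\mathcal D(t_*))+\int\Lambda'(E-\mathcal D)-4\sigma.$$

For the first fluid, $\frac12\sum\chi_k\|U_{n_k}\|^2\le E-B$. Integrating the derivative of $\mu(E-B)$, and using (5.2) and (5.3), gives

$$\mu(E-B)+\int\mu\langle\Sigma,DU\rangle\le\mu(t_*)(E-\mathcal D(t_*))-\int\Lambda'(E-\mathcal D)+\sigma.$$

Adding the two inequalities,

$$\tfrac12\int_\Omega\operatorname{tr}M+\int\big(\Lambda\langle T,Du\rangle+\mu\langle\Sigma,DU\rangle\big)\le E-\mathcal D(t_*)-3\sigma. \tag{5.5}$$

We compare this dissipation with that of the mixture through the identity

$$\Lambda\langle T,Du\rangle+\mu\langle\Sigma,DU\rangle=\langle S,Dv\rangle+\frac\mu\Lambda\langle S-\Sigma,Dv-DU\rangle.$$

Because $(Dv,S)\in\mathcal A$, monotonicity gives

$$\langle S-\Sigma,Dv-DU\rangle=\sum\chi_k\langle S-S_{n_k},Dv-DU_{n_k}\rangle-g\ge-g.$$

Since $\mu\le\Lambda$, we conclude from (5.2), (5.4) and (5.5) that

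$$\rho\le e-j(t_*)-\sigma\qquad\text{on }(t_*,1].$$

**Step 5: conclusion.** Put $s=j$ on $[0,t_*]$ and $s=j(t_*)+\sigma$ on $(t_*,1]$. Then $s$ is nondecreasing and $\rho\le e-s$ on $[0,1]$. Take $a=\sup\{t:s(t)=0\}\le t_*$ and $\sigma_0(t)=\int_a^ts$. ∎

## 6. Restoring the constitutive law

Mollifying or perturbing a pair destroys the constitutive law. We restore it by solving a monotone equation. Write

$$[D,G]_t=\|D\|_{L^p((a,t)\times\Omega)}+\|G\|_{L^{p'}((a,t)\times\Omega)}.$$

**Lemma 6.** *Let $(v,S)$ be a pair on $[a,1]$. Let $\hat v\in L^p(V)$ and $\hat S\in L^{p'}$, and let $(D^\circ,S^\circ)\in\mathcal A$ a.e. Suppose $[Dv,S]_1$, $[D\hat v,\hat S]_1$ and $[D^\circ,S^\circ]_1$ are at most $K$. Then there are $z\in C([a,1];H)\cap L^p(V)$ and $\tilde S\in L^{p'}$ such that, with $\tilde v=\hat v+z$,*

$$\partial_tz=\operatorname{div}(\tilde S-\hat S)\ \text{ in }V^*,\qquad z(a)=0,\qquad(D\tilde v,\tilde S)\in\mathcal A\ \text{ a.e.}$$

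*Moreover $[D\tilde v,\tilde S]_1\le C_K$, and*

$$\|z(t)\|^2\le C_K[D\hat v-D^\circ,\hat S-S^\circ]_t, \tag{6.1}$$

$$|\mathcal D_{\tilde v}(t)-\mathcal D_v(t)|\le C_K[D\hat v-Dv,\hat S-S]_t+\varpi\big(\sup_{s\le t}\|z(s)\|\big). \tag{6.2}$$

*Here $\varpi$ is nondecreasing, $\varpi(0+)=0$, and $\varpi$ depends only on $v,S,K$.*

In the inviscid case we simply take $z=0$.

*Proof.* Existence follows from the Galerkin method and Lemma 1. There is no convective term, so the limit has $\partial_tz\in L^{p'}(V^*)$. Hence $z\in C(H)$, and it satisfies the identity needed for Lemma 1:

$$\tfrac12\|z(t)\|^2=-\int_a^t\langle\tilde S-\hat S,D\tilde v-D\hat v\rangle. \tag{6.3}$$

Coercivity and Young's inequality give the bound $C_K$, both for the approximations and for the limit. Replacing $(D\hat v,\hat S)$ by $(D^\circ,S^\circ)$ in (6.3), and using monotonicity, gives (6.1). Also by (6.3),

$$\mathcal D_{\tilde v}(t)=\int_a^t\Big(\langle\hat S,D\hat v\rangle+\langle\hat S,Dz\rangle+\langle\tilde S-\hat S,D\hat v\rangle\Big)-\tfrac12\|z(t)\|^2.$$

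Up to the first error in (6.2), the integral equals

$$\mathcal D_v(t)+\int_a^t\langle S,Dz\rangle+\int_a^t\langle\tilde S-\hat S,Dv\rangle.$$

Approximate $S$ within $\eta$ in $L^{p'}$ by a smooth compactly supported field, and integrate by parts in space. Approximate $v$ within $\eta$ in $L^p(V)$ by an element of $C^1([a,1];V)$, use the equation for $z$, and integrate by parts in time. The last two integrals are then bounded by $C_K\eta+C_\eta\sup_{s\le t}\|z(s)\|$. Taking the infimum over $\eta$ gives (6.2). ∎

**Lemma 7.** *Let $(v,S)$ be a pair on $[a,1]$ with defect at most $\rho$. Suppose $\rho+\frac12\|v\|^2\le\Phi$ a.e., where $\Phi\in C((a,1])$. For each tolerance $\eta$ there is a regular pair $(\tilde v,\tilde S)$ with the same initial value and with residual $\tilde f$, such that*

$$\Gamma(\tilde f)+\tfrac12\|\tilde v\|^2\le\Phi+\eta,\qquad|\mathcal D_{\tilde v}-\mathcal D_v|\le\eta\qquad\text{on }(a,1].$$

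*If $v\in C((a,1];H)$, we may also require $\big|\|\tilde v\|^2-\|v\|^2\big|\le2\eta$.*

*Proof.* The force $f_h=\partial_tv_h+\operatorname{div}((v\otimes v)_h-S_h)$ is continuous with values in $Y$, and (2.4) gives $\Gamma(f_h)\le\rho_h$.

Take a smooth, locally finite partition of unity $(\chi_k)$ with compact supports in $(a,1]$. Set

$$\hat v=\sum\chi_kv_{h_k},\qquad\hat S=\sum\chi_kS_{h_k},\qquad\hat M=\sum\chi_k(v\otimes v)_{h_k}\ge\hat v\otimes\hat v.$$

Given a tolerance $\eta_1(t)\le t-a$, use (2.1) to choose the $h_k$ so that

$$[D\hat v-Dv,\hat S-S]_t+\sum(\chi_k+|\chi_k'|)\|v_{h_k}-v\|_Y+\sum\chi_k|\Phi_{h_k}-\Phi|\le\eta_1(t).$$

In particular $\hat v(t)\rightharpoonup v(a)$ as $t\downarrow a$. If $v$ is strongly continuous on $(a,1]$, we also require $\|\hat v-v\|\le\eta_1$.

Apply Lemma 6 with $(D^\circ,S^\circ)=(Dv,S)$ and $K=[Dv,S]_1+1$. The resulting pair is regular, with residual

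$$\tilde f=\sum\chi_kf_{h_k}+\sum\chi_k'(v_{h_k}-v)-\operatorname{div}(\hat M-\hat v\otimes\hat v)+\operatorname{div}(\tilde v\otimes\tilde v-\hat v\otimes\hat v).$$

By (2.2), $\Gamma(\tilde f)+\frac12\|\tilde v\|^2\le\Phi+C\eta_1+C\|z\|$. By (6.1) and (6.2), all errors at time $t$ are bounded by a fixed function of $\eta_1(t)$ that tends to zero with its argument. Choose $\eta_1$ small enough. ∎

## 7. The convex integration step

**Proposition 8.** *Let $1<p\le p_*$, or consider the inviscid case with $d\ge2$. Let $(v,S)$ be a regular pair on $[a,1]$ with residual $f$, and let $a<a'<1$ and $0<\theta<1$. Let $m\in C([a',1])$ with $m\ge0$ and $m(a')=0$, and let $y\in C([a',1];Y)$ with $\Gamma(y)\le1$.*

*Then there are regular pairs $(v_n,S_n)$, equal to $(v,S)$ on $[a,a']$ and with residuals $f_n$, for which the following hold. All terms $o(1)$ are uniform on $[a',1]$.*

(i) $\Gamma(f_n-f+my)\le\theta m+o(1)$.

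(ii) $\|v_n\|^2=\|v\|^2+\|v_n-v\|^2+o(1)$, *and*
$$\tfrac12\|v_n-v\|^2\le(1+\theta)m+o(1),\qquad\liminf\int_{a'}^1\tfrac12\|v_n-v\|^2\ge(1-\theta)\int_{a'}^1m.$$

(iii) *If $p<p_*$, then $\mathcal D_{v_n}-\mathcal D_v=o(1)$, and $\int\langle S_n-S,D\phi\rangle\to0$ for every $\phi\in L^p(V)$.*

(iv) *If $p=p_*$ and $m\le1$, then*
$$|\mathcal D_{v_n}(t)-\mathcal D_v(t)|\le C\Big(\int_{a'}^tm\Big)^{(p-1)/2}+o(1),$$
*where $C$ depends only on $\theta$, $\mathcal A$, $\Omega$ and an upper bound for $\mathcal D_v(1)$.*

*Proof.* Let $\beta\in(0,1)$ be small. It will depend only on $\theta$ and $d$.

**Step 1: the profile.** Fix $\Theta_0\in C_c^\infty(\mathbb R^d)$ with $\|\partial_2^2\Theta_0\|_2=1$. Writing $x=(x_1,x')$, put $\Theta(x)=\beta^{2-(d-1)/2}\Theta_0(x_1,x'/\beta)$ and

$$W=\partial_2^2\Theta\,e_1-\partial_1\partial_2\Theta\,e_2,\qquad R=W_1^2,$$
$$N=\partial_1\partial_2\Theta\,(e_1\otimes e_2+e_2\otimes e_1)-2\partial_1^2\Theta\,e_2\otimes e_2.$$

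Then $\operatorname{div}W=0$, $\int W=0$, $\int R=1$ and $\partial_1W=\operatorname{div}N$. With $c=\beta^{-d/2}$, scaling gives

$$\|W\otimes W-R\,e_1\otimes e_1\|_1+c\|N\|_1+c^{-1}\|R\|_2\le C_d\beta^{1/2}. \tag{7.1}$$

Set $W_r=r^{-d/2}W(\cdot/r)$, $N_r=r^{-d/2}N(\cdot/r)$ and $R_r=r^{-d}R(\cdot/r)$.

**Step 2: the schedule.** In the definition of bars, choose $\psi$ with $\psi^2\le1+\beta$. By Lemma 2(b) and a partition of unity in time, there are finitely many bars $b_j$ and continuous $\lambda_j\ge0$ such that

$$\sum\lambda_j=1,\qquad\Big\|y-\sum\lambda_jb_j\Big\|_Y\le\beta\quad\text{on }[a',1].$$

Divide time into slots $[t_i,t_i+1/n]$, where $t_i=a'+i/n$. Assign a bar to each slot so that the indicator of the slots assigned to $b_j$ converges weak-$*$ to $\lambda_j$. For example, use the proportions $\lambda_j$, rounded, in blocks of about $\sqrt n$ slots.

**Step 3: the moving jet.** Consider a slot whose bar has data $x_0,L,\xi$. Rotate the profile so that $e_1$ becomes $\xi$. Put

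$$s=n(t-t_i),\qquad X=x_0+sL\xi,\qquad\alpha=\sqrt{2m(t_i)},\qquad A(t)=\alpha\psi(s).$$

If $\alpha=0$, the fields in this step are zero. Otherwise define $r$ by

$$\alpha\,c\,r^{-d/2}=nL.$$

Then $r\to0$ uniformly over the slots as $n\to\infty$. With all profiles evaluated at $x-X$, set

$$w^0=AW_r,\qquad q=\frac{A^2}{nL}R_r\,\xi.$$

By (7.1), $\|q\|_2\le C_d\beta^{1/2}\alpha$. Also $\|q\|_1=O(1/n)$.

We now make $q$ divergence-free while keeping compact support. Fix $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near the bar; on the torus, take it supported in a coordinate ball. Using the Newtonian potential on $\mathbb R^d$, put

$$\Psi_{kl}=\Delta^{-1}(\partial_lq_k-\partial_kq_l),\qquad\pi=\Delta^{-1}\operatorname{div}q,\qquad w^1=\operatorname{div}(\chi\Psi)\in\mathcal V.$$

Let $\mathbb P$ be the Leray projector on $\mathbb R^d$. For large $n$,

$$w^1=\chi\,\mathbb Pq+\Psi\nabla\chi=q-\nabla(\chi\pi)+\mathcal Lq,\qquad\mathcal Lq:=\pi\nabla\chi+\Psi\nabla\chi.$$

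The supports of $q$ and $\nabla\chi$ stay a fixed distance apart. So the terms containing $\nabla\chi$ are given by fixed smooth kernels acting on $q$, and they are $O(1/n)$ in $C^1$. In particular,

$$\|w^1\|\le C_d\beta^{1/2}\alpha+o(1). \tag{7.2}$$

Both $w^0$ and $w^1$ vanish near the ends of each slot, so they are smooth in time.

**Step 4: the force.** Since $\dot X=nL\xi$, we have

$$\partial_tw^0=A'W_r-\operatorname{div}(AnL\,N_r),\qquad\partial_tq=\frac{(A^2)'}{nL}R_r\xi-\operatorname{div}(A^2R_r\,\xi\otimes\xi).$$

The gradient $\nabla(\chi\pi)$ is zero in $Y$. Therefore, in $Y$,

$$\partial_t(w^0+w^1)+\operatorname{div}(w^0\otimes w^0)=F_n+\operatorname{div}M_n,$$

where

$$M_n=A^2(W_r\otimes W_r-R_r\,\xi\otimes\xi)-AnL\,N_r,\qquad F_n=\frac{\alpha^2}L(\psi^2)'(s)R_r\xi+A'W_r+\mathcal L\partial_tq.$$

By (7.1) and the choice of $r$, we have $\|M_n\|_1\le C_d\beta^{1/2}\alpha^2$.

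The forces $F_n$ are bounded in $L^\infty_tL^1_x$, uniformly in $n$. For the second term this holds because $nr^{d/2}$ is bounded. For the third it holds because the kernel of $\mathcal L$ is smooth.

Test $F_n$ with a continuous field $\phi$. By (2.3), the first term integrates over a slot assigned to $b_j$ to $-\frac1n\big(m(t_i)\langle b_j,\phi\rangle+o(1)\big)$. The second term tends to zero, since $W_r$ has mean zero and shrinking support. The time primitive of the third is $\mathcal Lq=O(1/n)$. Hence the uniformly bounded measures $k_n=F_n+m\sum\lambda_jb_j$ satisfy

$$\sup_t\Big|\int_{a'}^t\langle k_n,\phi\rangle\Big|\to0\qquad\text{for every continuous }\phi.$$

With $P$ from Lemma 2(a), put $w^2(t)=-\int_{a'}^tPk_n$. For fixed $P$, this tends to zero in $C_tC^1_x$. Let the parameter $\eta$ of $P$ tend to zero slowly as $n\to\infty$. Then

$$\|w^2\|_{C^1}=o(1),\qquad\|\partial_tw^2+k_n\|_Y=o(1).$$

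Set $w_n=w^0+w^1+w^2$. Since $m(a')=0$, both $w_n$ and $\partial_tw_n$ vanish at $a'$. Using (7.2) and $\alpha^2=2m+o(1)$, we obtain

$$\|\partial_tw_n+\operatorname{div}(w_n\otimes w_n)+my\|_Y+\big|\tfrac12\|w_n\|^2-m\psi(s)^2\big|\le C_d\beta^{1/2}m+o(1). \tag{7.3}$$

Scaling and the boundedness of $\mathbb P$ on Lebesgue spaces give

$$\|w_n\|_{3/2}=o(1),\qquad\|\nabla w_n\|_l\le C_{\beta,l}\,\alpha\,r^{d/l-d/p_*}+o(1)\quad(1<l\le p_*). \tag{7.4}$$

**Step 5: the stress.** We apply Lemma 6 on $[a',1]$ with $\hat v=v+w_n$.

If $p<p_*$, then $Dw_n\to0$ in $L^p$ by (7.4). Take $\hat S=S$ and $(D^\circ,S^\circ)=(Dv,S)$.

If $p=p_*$, then (7.4) gives $\|Dw_n\|_p\le C_\beta\sqrt m+o(1)$ and $\|Dw_n\|_1=o(1)$. Put

$$B_n=\{|Dw_n|>1\},\qquad G_n=1_{B_n}\mathsf S(Dw_n).$$

Then $|G_n|\le C\min(|Dw_n|,|Dw_n|^{p-1})$. Extend $G_n$ by zero to $t<a'$. Let $\hat G_n$ be a backward time mollification with $\|\hat G_n-G_n\|_{L^{p'}}\le1/n$, and take $\hat S=S+\hat G_n$. Let $(D^\circ,S^\circ)$ equal $(Dw_n,G_n)$ on $B_n$ and $(Dv,S)$ elsewhere. Note that $|B_n|\to0$ and $1_{B_n^c}Dw_n\to0$ in $L^p$.

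In both cases $[D\hat v-D^\circ,\hat S-S^\circ]_1\to0$, and $\hat S-S\to0$ in $C_tL^1_x$. Lemma 6 gives pairs $(v_n,S_n)$ with $v_n=v+w_n+z_n$ and $z_n\to0$ in $C(H)$. They are regular, with

$$f_n=f+\partial_tw_n+\operatorname{div}(v_n\otimes v_n-v\otimes v)-\operatorname{div}(\hat S-S).$$

The set $v([a',1])$ is compact in $L^2$, while $w_n$ is bounded in $L^2$ and tends to zero in $L^{3/2}$. Hence

$$v_n\otimes v_n-v\otimes v-w_n\otimes w_n\to0\quad\text{in }C_tL^1_x.$$

For small $\beta$, (i) and (ii) now follow from (7.3), because $\psi^2\le1+\beta$ and $\int\psi^2=1$.

The dissipation bounds in (iii) and (iv) follow from (6.2). For (iv) we use $\|\sqrt m\|_{L^p(a',t)}\le(\int_{a'}^tm)^{1/2}\le1$, and the fact that $K$ depends only on the stated quantities. Finally, if $p<p_*$, then $\operatorname{div}(S_n-S)=\partial_tz_n$ is bounded in $L^{p'}(V^*)$ and tends to zero in distributions. This completes (iii). ∎

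## 8. Proofs of the theorems

### Theorems 1 and 3

It suffices to construct the solution on $[0,1]$. We can then restart at a time in $(\frac12,1)$ at which the energy equality holds, and repeat.

Take the pair from Proposition 5. If $a=1$, we are done. Otherwise we keep it unchanged on $[0,a]$, and continue to count dissipation from time $0$. Apply Lemma 7 on $[a,1]$ with $\Phi=E-\mathcal D_v-\sigma_0$ and $\eta=\sigma_0/3$. This gives a pair $(v^1,S^1)$, regular on $(a,1]$, which satisfies the case $k=1$ of

$$\Gamma(f^k)<e_k:=E-\mathcal E_{v^k}\qquad\text{on }(a,1]. \tag{8.1}$$

**Iteration.** Suppose (8.1) holds for some $k$. Choose $a'>a$ and a continuous function $\chi$ with values in $[0,1]$ that vanishes on $[a,a']$. For $\kappa<1$ close to $1$, compactness gives $\Gamma(f^k)\le\kappa e_k$ on $[a',1]$. Put $\theta=(1-\kappa)/3$. These choices can be made so that

$$\int_a^1\big(1-(1-\theta)\kappa\chi\big)e_k<4^{-k-1}.$$

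Apply Proposition 8 with $m=\chi\kappa e_k$ and $y=f^k/(\kappa e_k)$. On $[a',1]$ the new pairs satisfy

$$\Gamma(f_n)\le\kappa e_k-m+\theta m+o(1),\qquad E-\mathcal E_{v_n}\ge e_k-(1+\theta)m-o(1).$$

The second bound exceeds the first by at least $\theta e_k-o(1)$. So for large $n$ we obtain a pair $(v^{k+1},S^{k+1})$ that satisfies (8.1). By (ii) and (iii), we may also require

$$\int_a^1e_{k+1}\le4^{-k-1},\qquad\int_a^1\tfrac12\|v^{k+1}-v^k\|^2\le\int_a^1e_k+4^{-k},$$

$$\Big|\int_0^1\langle S^{k+1}-S^k,Dv^j\rangle\Big|\le2^{-k}\qquad(j\le k). \tag{8.2}$$

**The limit.** The sequence $v^k$ is Cauchy in $L^2(0,1;H)$. Call its limit $v$. The energies and defects are bounded by $E$. So along a subsequence, $v^k\to v$ in $C([0,1];Y)$ and weakly in $L^p(V)$, and $S^k\rightharpoonup S$ in $L^{p'}$. Since $\int_a^1\Gamma(f^k)\to0$, equation (1.2) holds.

By (8.2),
$$\int_0^1\langle S,Dv^j\rangle=\mathcal D_{v^j}(1)+O(2^{-j}).$$
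Letting $j\to\infty$ along the subsequence gives $\mathcal D_{v^j}(1)\to\mathcal D_v(1)$. By Lemma 1, $(Dv,S)\in\mathcal A$ a.e.

Applying Lemma 1 on $(0,t)$ and on $(t,1)$ shows that $\mathcal D_{v^j}(t)\to\mathcal D_v(t)$ for every $t$. Weak lower semicontinuity then gives $\mathcal E_v(t)\le E$ for every $t$. Finally,
$$\int_0^1(E-\mathcal E_v)=\lim_k\int_a^1e_k=0,$$
so equality holds almost everywhere. ∎

### Theorem 2

Again it suffices to work on $[0,1]$. On $[j,j+1]$ we then restart with the error function $2^{-j-1}\omega(t-j)$.

We may assume $\omega(t)\le t$. Put $\rho_0=(c_0\omega)^{2/(p-1)}$, with $c_0\in(0,1)$ to be chosen. Lemma 3 with $\Lambda=1$ and $\epsilon=\rho_0/d$ gives a pair $(u,T)$ starting from $v_0$. It is strongly continuous for $t>0$, has defect at most $\rho_0/2$, and satisfies $\mathcal E_u\le E$. Apply Lemma 7 with $\Phi=\frac12\rho_0+\frac12\|u\|^2$ and $\eta=\rho_0/5$. This gives a regular pair $(v^0,S^0)$ with

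$$\Gamma(f^0)<\rho_0,\qquad\mathcal E_{v^0}\le E+\rho_0.$$

Choose continuous $\chi_k:[0,1]\to[0,1]$ that vanish near $0$ and equal $1$ on $[2^{-k},1]$. Define

$$m_k=\chi_k\rho_k,\qquad\rho_{k+1}=\rho_k-\tfrac12m_k.$$

Then $\sum m_k\le2\rho_0$, and $\rho_k\le2^{j-k}\rho_0$ on $[2^{-j},1]$ for $k\ge j$. Taking $j=\lfloor k/2\rfloor$ gives

$$\int_0^tm_k\le\int_0^t\rho_k\le3\cdot2^{-k/2}\rho_0(t). \tag{8.3}$$

Suppose $\Gamma(f^k)<\rho_k$ and $\mathcal E_{v^k}\le E+1$. Apply Proposition 8 with $m=m_k$, $y=f^k/\rho_k$ and $\theta=\frac14$. For large $n$ we obtain a regular pair with $\Gamma(f^{k+1})<\rho_{k+1}$ and

$$\|v^{k+1}-v^k\|^2\le3m_k+2^{-k},$$
$$\mathcal E_{v^{k+1}}\le\mathcal E_{v^k}+2m_k+C\Big(\int_0^tm_k\Big)^{(p-1)/2}+2^{-k}\rho_0.$$

Here $C$ depends only on $E$, $\mathcal A$ and $\Omega$. Summing these inequalities and using (8.3),

$$\mathcal E_{v^{k+1}}\le E+C'\rho_0^{(p-1)/2}=E+C'c_0\,\omega,$$

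where $C'$ is independent of $k$ and $c_0$. Choose $c_0\le1/C'$. Then the induction continues, and $\mathcal E_{v^k}\le E+\omega$ for all $k$.

The sequence $v^k$ converges in $H$, locally uniformly on $(0,1]$, and hence also in $L^2(0,1;H)$. Pass to a subsequence that converges in $C([0,1];Y)$ and weakly in $L^p(V)\times L^{p'}$. By (8.3) and Lemma 4, the limit $(v,S)$ is a weak solution. By Lemma 1, $\mathcal E_v\le E+\omega$. Since $\omega(0+)=0$, this bound and weak continuity give strong continuity at $t=0$. ∎

**Remark.** Suppose $\Omega$ is a Lipschitz domain and $H$ contains no nonzero rigid motion. In the inviscid case we may then take $Z_2=H\cap H^1$. Korn's inequality gives all the properties of $Z$ listed in Section 2, and the proof is unchanged. The solution in Theorem 3 then satisfies (1.2) for all divergence-free $\phi\in C^1(\overline\Omega)$ tangent to the boundary.
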